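\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newtheorem*{main}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fct}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{qst}[thm]{Question}
\renewcommand{\theenumi}{\roman{enumi}}

\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\rx}{\mathbf{x}}
\newcommand{\ry}{\mathbf{y}}
\newcommand{\rG}{\mathbf{G}}
\newcommand{\rs}{\boldsymbol{\sigma}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{On the theory of random variables over a random graph}
\author{Claude}
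\date{Autonomous unpublished manuscript}

\keywords{random variables; continuous logic; stability; random regular graphs; $f$-invariant}

\begin{abstract}
  Nous considérons, en logique continue, l'espace des variables aléatoires sur les sommets d'un grand graphe formé de $r$ permutations aléatoires.
  Sa théorie admet une limite, qui est stable et décidable, et dans laquelle tout type est déterminé par sa partie existentielle.

  \bigskip \noindent
  We consider, in continuous logic, the space of random variables on the vertices of a large graph made of $r$ random permutations.
  Its theory has a limit, about which we show:
  \begin{enumerate}
  \item It is stable.
  \item It eliminates quantifiers down to existential formulae.
  \item It is decidable.
  \end{enumerate}
  Stability and decidability also hold for random regular graphs.
  The proofs treat the limit as a Hrushovski construction whose predimension is Bowen's $f$-invariant.
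\end{abstract}

\maketitle

\section*{Introduction}

Ben Yaacov \cite{BY} showed that atomless spaces of $[0,1]$-valued random variables are stable, and that randomisation preserves stability.
The model companion of the theory of measure preserving actions of a free group is stable as well \cite{BHI}.
In each of these cases the type of a tuple is a joint distribution, and quantifiers over random variables can be eliminated.
Things look very different when the probability space is the vertex set of a large sparse random graph.
One quantifier then expresses the independence ratio, the minimum bisection, or the ground state energy of a diluted spin glass, and alternating quantifiers express the values of games whose moves are colourings of the whole graph.
We show that this structure is nonetheless tame.

For a tuple $\sigma$ of $r$ permutations of $V = \{1,\dots,n\}$, let $\cM_\sigma$ be the space $L^1(V,[0,1])$, in the language $\{0,\neg,\frac12,\dot-\}$ of \cite{BY}, expanded by the maps $X \mapsto X \circ \sigma_s^{\pm1}$.
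For a regular graph we expand instead by the operator which averages over the neighbours.

\begin{main}
  Let $\sigma$ consist of $r$ independent uniform permutations of $n$ points.
  As $n \to \infty$, the value of each sentence in $\cM_\sigma$ tends in probability to a constant.
  The resulting complete theory $T_r$ has the following properties.
  \begin{enumerate}
  \item It is stable.
  \item Modulo $T_r$, every formula is a uniform limit of continuous combinations of formulae $\inf_{\bar Y} \psi(\bar X,\bar Y)$ with $\psi$ quantifier-free.
  \item It is decidable: an algorithm computes the value of any given sentence to any given precision.
  \end{enumerate}
  Convergence, stability and decidability also hold for uniform random $r$-regular graphs, $r \geq 3$, on an even number of vertices.
\end{main}

Our main concern is with the three numbered assertions.
Stability is in fact much more robust than stated: for every $C$, long enough ladders occur with probability less than $e^{-Cn}$ (Corollary~\ref{cor:Ladders}).
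It therefore holds in every random model whose density is at most exponential in $n$.

We know of no published proof that the limit exists, so we prove this along the way.
For existential sentences this is local-global convergence, conjectured by Hatami, Lovász and Szegedy \cite{HLS}.
Particular limits were obtained in \cite{BGT,AL}; see \cite{CM} for recent progress on non-convex mean field models, and \cite{BZ} for real valued logics which aggregate over vertices rather than over sets.
Thornton \cite{Tho} points out that local-global statistics amount to the existential theory, and remarks without proof that existential equivalence of actions implies elementary equivalence.
Theorem~\ref{thm:Existential} proves this, with parameters, for the actions considered here.

The closest precedent is the work of Baldwin and Shelah \cite{BS}, who obtained stability and near model completeness for the almost sure theories of Shelah and Spencer \cite{SS} by viewing them as Hrushovski constructions.
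We follow their plan, with colourings in place of finite sets of vertices.
The predimension is the exponent of the expected number of colourings, which is Bowen's $f$-invariant \cite{Bow}.
The difficulty is that the second moment method, which gives the extension axioms in \cite{SS}, gives only sufficient conditions for colourings to exist \cite{BBS,Shr}.
To replace it we borrow quiet planting \cite{AC,CKPZ}, the pinning lemma \cite{Mon,CKPZ}, endogeny \cite{AB}, the entropy descent of Otto and Villani \cite{OV}, the link between noise sensitivity and multiple optima \cite{Cha}, and Marton's coupling \cite{Mar}.

Section~\ref{sec:Dim} introduces the predimension and closed towers of colourings.
Section~\ref{sec:Plant} shows that whatever occurs in a graph can be planted quietly in a graph of any other size.
Section~\ref{sec:Ext} deduces the extension property of closed towers.
Types, convergence and decidability are dealt with in Section~\ref{sec:Types}, and stability in Section~\ref{sec:Stable}.

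\section{Labellings and their dimensions}
\label{sec:Dim}

\subsection{Coarse dimension}

We work in an $\aleph_1$-saturated model $\fU$ of $ZC$, Zermelo set theory with choice.
We do not assume that $\fU$ is elementarily equivalent to the standard universe, and this will give decidability.
The finite estimates we use (Stirling's formula, laws of large numbers, Azuma's inequality) are provable in $ZC$ with explicit error terms, so they hold in $\fU$.

Let $n \in \fU$ be an infinite integer and let $V = \{1,\dots,n\}$ carry the Loeb measure.
A \emph{colouring} is an internal map into a standard finite set.
Laws, entropies $H$ and mutual informations $I$ of colourings refer to a uniform vertex, and we take standard parts without mention.
Laws are compared in total variation.
Real constants in definable conditions are tacitly replaced with rational approximations.

For $a \in \fU$ and countable $A \subseteq \fU$, let $\delta(a/A)$ be the infimum of $n^{-1}\log |D|$, modulo infinitesimals, over the sets $D \ni a$ definable over $A$ and $n$.
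A permutation may have infinite dimension, but we only use its difference from $n^{-1} \log$ of the size of an ambient set.
A \emph{conjugate} of $a$ over $A$ is an element of the same type over $A,n$.

\begin{fct}
  \label{fct:Dim}
  \begin{enumerate}
  \item We have $\delta(ab/A) = \delta(a/Ab) + \delta(b/A)$ and $\delta(a/Ab) \leq \delta(a/A)$.
  \item For countable $B \supseteq A$, some conjugate $a'$ of $a$ over $A$ is \emph{independent} from $B$, i.e., $\delta(a'/B) = \delta(a/A)$.
    Almost every member $a$ of a $B$-definable hyperfinite set $D$ is \emph{generic} over $B$, i.e., $\delta(a/B) = n^{-1}\log|D|$.
  \item A non-strict lower bound on $\delta(a/A)$ is type-definable in $a,A$.
  \item If $a$ is drawn from an internal distribution then $\bE\,\delta(a) \geq H(a)/n$.
  \end{enumerate}
\end{fct}
\begin{proof}
  For the first two items see \cite{Hru}; only counting and saturation are used.
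  The third says that $a$ avoids all small definable sets.
  For the last, $H(a) \leq O(1) + \bE \log |\text{cell of } a|$ for each finite definable partition, and we apply monotone convergence.
\end{proof}

\subsection{The predimension}

Fix a set $S$ of $r$ free generators.
A \emph{graph} is an internal tuple $\sigma = (\sigma_s)_{s \in S}$ of permutations of $V$.
Its edge $(v,s)$ joins the \emph{tail} half-edge $(v,s)$ to the \emph{head} half-edge $(\sigma_s v,s^{-1})$.
We let $\dist(\sigma,\tau)$ be $1/n$ times the number of edges of $\sigma$ not in $\tau$.
Now $\cM_\sigma$ is built on the Loeb space, and is $\aleph_1$-saturated.
By induction, the value of a formula is uniformly continuous in $\sigma$, uniformly in its arguments.

A \emph{labelling} $x$ of $\sigma$ consists of a colouring of the vertices and a colouring of the edges.
We identify it with the function whose value $x(v)$ lists the colour of $v$ and the labels $\partial_s x(v)$, $s \in S^{\pm1}$, of its $2r$ half-edges.
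Changes on a null set affect neither laws nor dimensions, and we make them freely.
The join of two labellings is $xy$.
We write $y \leq x$ if $y$ is a function of $x$ and each $\partial_s y$ is a function of $\partial_s x$.
Let $\Sigma(x)$ be the set of all graphs of which $x$ is a labelling, and put
\[
  \Phi(x) = H(x) - \sum_{s \in S} H(\partial_s x), \qquad \Phi(x|y) = \Phi(xy) - \Phi(y).
\]
If $x$ has at most $M$ values over each value of $y$, and likewise on edges, then $\Phi(x|y)$ is continuous in the joint law, with a modulus depending only on $M$.

By Stirling's formula $|\Sigma(x)| = n!^r \exp(-n\sum_s H(\partial_s x) + o(n))$, and there are $n!^r e^{n\Phi(x)+o(n)}$ pairs $(\sigma,x)$ with a given empirical law.
Thus
\[
  h(\sigma,x) := \delta(\sigma,x) - r n^{-1}\log n! \leq \Phi(x).
\]
Call $\sigma$ \emph{admissible} if $h(\sigma) > -\infty$.
From now on the graphs in our statements are admissible, and different graphs may have different sizes.
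A uniform graph has $k$ disjoint cycles of bounded length with probability at most $O(1)^k/k!$.
Hence in an admissible graph almost every ball of standard radius $R$ is a copy of the ball $B_R$ of the Cayley tree.

\begin{dfn}
  The \emph{deficiency} of $x$ is $d(x) = \Phi(x) - h(\sigma,x) \geq 0$.
  Put $d^*(y) = \inf_{x \geq y} d(x)$.
  The \emph{excess} of $y$ is
  \[
    e(y) = d(y) - d^*(y) = \sup_x \bigl[ \delta(x/\sigma y) - \Phi(x|y) \bigr].
  \]
  The graph is indicated by a subscript when necessary.
\end{dfn}

In other words, $e(y) \leq c$ says that for each joint law there are at most $e^{n(\Phi(x|y)+c+o(1))}$ labellings $x$.
This condition is type-definable and invariant under isomorphism.
For $x \geq y$ we have
\begin{equation}
  \label{eq:Chain}
  e(x) - e(y) \leq d(x) - d(y) = \Phi(x|y) - \delta(x/\sigma y).
\end{equation}
If $x \geq y$ and $d(x) \leq d^*(y) + \eta$ then $e(x) \leq \eta$.

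Let $x^{(1)}$ label each vertex by the values of $x$ on its ball of radius one, and each edge by the values of $x$ at its ends.
Iterating gives $x^{(R)}$.
A labelling with the law of $x^{(R)}$ is necessarily of the form $x'^{(R)}$.
The \emph{process} of a family of labellings is the joint law of all their $x^{(R)}$.
Put $K_L(x) = \Phi(x) - \Phi(x^{(L)})$, so $K_L(x) \leq e(x)$.
Expanding, $K_1(x)$ is $\sum_s I(x;x\circ\sigma_s|\partial_s x)$ plus the total correlation of the $2r$ neighbouring values given $x$.
So $K_L$ is non-negative and increases with $L$.

The law $p$ of $x$ determines a \emph{Markov chain} on the Cayley tree, which gives a consistent configuration on a finite subtree the probability $\prod_v p(x_v)/\prod_e p(x_e)$.
Here $p(x_e)$ is the marginal probability of the label of the inner edge $e$.
By Pinsker's inequality and induction on $L$, if $K_L(x)$ is small then the law of $x^{(L)}$ is close to that of the chain, uniformly in the alphabet.

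\begin{dfn}
  A \emph{tower} is a sequence of labellings $A = (a_j)$ with $a_j^{(1)} \leq a_{j+1}$.
  It is \emph{closed} if $e(a_j) \to 0$ and $d(a_j)$ is bounded.
\end{dfn}

We pass freely to subsequences.
Nearly minimising $d$ at each step, we see that every labelling begins a closed tower.
Let $A$ be closed, $z$ a colouring, and $p_R(v)$ the conditional law of $z^{(R)}$ given the $\sigma$-algebra generated by $A$.
Put
\[
  f_R = \lim_j \Phi(z^{(R)}|a_j) = \int \Bigl( H(p_R) - \sum_{s\in S} H(\partial_s p_R) \Bigr), \qquad f(z|A) = \inf_R f_R.
\]
This is the relative $f$-invariant.
Since $K_1(a_j) \to 0$ the sequence $f_R$ decreases, and since $e(a_j) \to 0$ we have $\delta(z/\sigma A) \leq f(z|A)$.
As $p_R$ is a measurable function of $(a_j(v))_j$, it makes sense over any tower with the same process.

\subsection{Changing edges}

Let $G$ be a partial graph, and call its unmatched half-edges \emph{free}.
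A labelling of $G$ is allowed arbitrary labels on these.
It \emph{marks} $G$ if the label of a half-edge tells whether it is free.
For such $x$, let $\Sigma(G,x)$ consist of the members of $\Sigma(x)$ containing $G$, and put
\[
  \kappa(\sigma/G,x) = n^{-1}\log|\Sigma(G,x)| - \delta(\sigma/Gx).
\]
Counting pairs $(G,x)$ shows that $0 \leq \kappa(\sigma/G,x) \leq d_\sigma(x)$.
For $x' \geq x$ let $c_G(x'|x)$ be the contribution of the free half-edges to $\sum_{s\in S} H(\partial_s x'|\partial_s x)$.
Define $e_G(x)$ as the supremum of $\delta(x'/Gx) - \Phi(x'|x) - c_G(x'|x)$ over labellings $x' \geq x$ of $G$.

\begin{lem}
  \label{lem:Rematch}
  Let $x \leq x'$ be labellings of $\sigma$ which mark $G \subseteq \sigma$.
  Then
  \begin{gather}
    \label{eq:Exchange}
    \delta(x'/Gx) = \delta(x'/\sigma x) + c_G(x'|x) + \kappa(\sigma/G,x') - \kappa(\sigma/G,x), \\
    \label{eq:Excess}
    e_G(x) \leq e_\sigma(x) \leq e_G(x) + \kappa(\sigma/G,x).
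  \end{gather}
  Moreover, joining a labelling $w$ to any labelling changes $h$, $d$ and $e$ by $O(H(w))$.
\end{lem}
\begin{proof}
  For \eqref{eq:Exchange}, expand $\delta(\sigma x'/Gx)$ in both orders.
  It implies the second inequality of \eqref{eq:Excess}.
  For the first, take a labelling $x'$ of $G$, make it independent from $\sigma$ over $Gx$, and move its new labels on free half-edges into the vertex colour.
  This gives a labelling of $\sigma$ and increases $\Phi$ by $c_G(x'|x)$.
  The last assertion holds for $h$ and $\Phi$, hence for $d$, $d^*$ and $e$.
\end{proof}

\begin{lem}
  \label{lem:Near}
  \begin{enumerate}
  \item If $\kappa(\sigma/G,x) \leq \eta$, then almost every member of $\Sigma(G,x)$ is within $O(\sqrt\eta)$ of a conjugate of $\sigma$ over $Gx$.
  \item Let $(\sigma_1,x_1)$ and $(\sigma_2,x_2)$ have the same size, the same law, and deficiency at most $\eta$.
    After renaming vertices and replacing each $\sigma_i$ with a conjugate over $x_i$, we have $x_1 = x_2$ a.e.\ and $\dist(\sigma_1,\sigma_2) = O(\sqrt\eta)$.
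  \end{enumerate}
  The constants depend only on $r$.
\end{lem}
\begin{proof}
  The set $\Sigma(G,x)$ is a copy of a product of symmetric groups.
  By Maurey's inequality \cite{Mau}, a $1$-Lipschitz function on it deviates from its mean by $t$ with probability at most $2e^{-c t^2 n}$, where $c = c(r)$.
  Apply this to the distance from each definable set containing $\sigma$, and use saturation.

  For (ii), rename so that $x_1 = x_2$ a.e.
  Deleting or inserting a point in a uniform permutation changes at most two values, so the uniform measures on $\Sigma(x_1)$ and $\Sigma(x_2)$ can be coupled at infinitesimal distance.
  Now use (i) with $G$ empty.
\end{proof}

\section{Quiet planting}
\label{sec:Plant}

Let $p$ be the law of a labelling $x$, and $n$ any infinite integer.
Represent $p$ by an internal law with the same support, whose marginals satisfy $p_s = p_{s^{-1}}$.
Put $\gamma = n^{-1/4}$.
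Choose the values $\rx(v)$ independently with law $p$.
For each $s \in S$ and label $a$, draw a Poisson integer $k$ of mean $\lambda = (1-\gamma)np_s(a)$, and a uniform matching of size $k$ between the $s$-tails and $s$-heads labelled $a$.
(This is impossible only with probability $\exp(-n^{\Omega(1)})$, and we then add no edges.)
We obtain a partial graph $\rG$.
Complete it to $\rs$ by matching its $o(n)$ free half-edges at random.
We call a sample of $(\rs,\rx)$ a \emph{planted copy} of $x$.

Counting gives $H(\rs,\rx) = r\log n! + n\Phi(x) + o(n)$.
By Fact~\ref{fct:Dim}, $d(\rx) = 0$ almost surely, and for $y \leq x$,
\begin{equation}
  \label{eq:D}
  \bE\, d(\ry) \leq D(x|y) := H(\rx|\rG,\ry)/n - \Phi(x|y).
\end{equation}
Our aim is to bound $D(x|y)$ by $e(y)$.
All bounds hold for every size $n$ of the planted copy.

\subsection{Markov labellings}

In this subsection $y \leq x$, there are at most $M \geq 2$ values of $x$ over each value of $y$, and likewise on edges.
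To \emph{pin} a vertex is to reveal the value of $x$ there.
The part of the tree \emph{behind} a half-edge $h$ is the component containing $h$ once its edge is cut.
We say that $h$ \emph{enters} a subtree $T$ if it lies outside $T$ and its partner lies in $T$.
The root is denoted $o$.

\begin{lem}
  \label{lem:Cavity}
  For $\theta_0 > 0$ there are $C = C(M,\theta_0)$ and a translation invariant random system on the Cayley tree as follows.
  It consists of three independent objects: the Markov chain $x$, a Bernoulli set of pinned vertices, and a family $\pi = (\pi_s)$ of laws on probability vectors.
  In addition each half-edge $h$ carries a probability vector $m_h$, its \emph{message}.
  For a finite subtree $T$, let $\cV_T$ be generated by $\pi$, by $y$ and the pinned values on $T$, and by the messages entering $T$.
  Put $\cV = \cV_{\{o\}}$.
  \begin{enumerate}
  \item Given $\pi$, and given $x$ and the pins on $T$, the entering messages are independent, with laws $m(x_h)\pi_s(dm)/p_s(x_h)$.
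    For $h$ in $T$, the message $m_h$ is the law of $x_h$ given the part $\cV_T^h$ of $\cV_T$ behind $h$.
  \item For $h$ in $T$, we have $\sum_v I(x_h;x_v|\cV^h_T) \leq C$, summing over $v \in T$ behind $h$.
  \item $H(x_o|\cV) - \sum_{s\in S} H(\partial_s x_o|\cV) \geq D(x|y) + \Phi(x|y) - \theta_0\log M$.
  \item Let $U_h \in \{x_h,\bot\}$ be given by a fixed rule from $x_h$, $m_h$ and independent randomness $\omega$, consisting of a global variable and i.i.d.\ variables on half-edges.
    Assume that the rule is almost surely continuous at $m_h$ and that $\bP(U_h \neq \bot) \leq \alpha$.
    Then for $T \ni o$,
    \[ H(x_o|\cV_T,\omega,(U_h)_{h \in T}) \geq H(x_o|\cV) - o_\alpha(1), \]
    where the error tends to zero with $\alpha$ at a rate depending only on $M,\theta_0$.
  \end{enumerate}
\end{lem}
\begin{proof}
  In the planted model pin each vertex with probability $\theta$, and let $O$ consist of $\rG$, $\ry$ and the pinned vertices with their values.
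  Let $\psi(\theta) = H(\rx_v|O,v)$ for uniform $v$.
  Let $\psi_{t,s}(\theta) = H(\rx_h|O,h)$ for a uniform free half-edge $h$ of direction $s$, in the model with $n-t$ vertices and the same means $\lambda$.
  These functions decrease, and $\Psi = \psi + \sum_{t \leq \log n}\sum_s 2^{-t}\psi_{t,s}$ is at most $(1+4r)\log M$.
  Put $C = (1+4r)\log M/\theta_0$, and choose $\theta$ minimising $\Psi(\theta) + C\theta$.
  Then $\theta \leq \theta_0$ and $\Psi(\theta) - \Psi(\theta+\beta) \leq C\beta$ for all $\beta>0$.

  Pinning a further proportion $\beta$ reveals the labels of any standard number of random free half-edges.
  Letting $\beta \to 0$, the labels of finitely many random free half-edges are independent given $O$, up to an infinitesimal error, for every standard $t$.
  The same holds for random vertices.
  Differentiating at $\theta$ gives $\sum_v I(\rx_h;\rx_v|O,h) \leq 2^tC$.

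  The probability of $(\rx,\rG)$ is
  \[
    \prod_v p(\rx_v) \prod_{s,a} e^{-\lambda}\lambda^k \frac{F^+!\,F^-!}{N^+!\,N^-!},
  \]
  where $N^\pm$ count the tails and heads of the given kind and $F^\pm = N^\pm - k$.
  Outside an event of probability $\exp(-n^{\Omega(1)})$ we have $N^\pm \sim np_s(a)$ and $F^\pm \sim \gamma np_s(a)$.
  Let a superscript $-T$ denote the deletion of a standard finite set of vertices.
  Then for consistent $\rx$,
  \begin{equation}
    \label{eq:Factor}
    \bP(\rx,\rG) \sim c\, \bP(\rx^{-T},\rG^{-T}) \prod_{v \in T} p(\rx_v) \Big/ \prod_{e \text{ meets } T} p(\rx_e),
  \end{equation}
  where $c$ does not depend on the labels.

  Let $\pi_s$ be the empirical distribution, over free half-edges $h$ of direction $s$, of the law of $\rx_h$ given $O$.
  If $h$ is matched to a half-edge at $u$, let $m_h$ be the law of $\rx_h$ given $O^{-u}$, computed in the model on $V \smallsetminus \{u\}$.
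  Our system is the standard part of what is seen from a uniform vertex.

  Let $T$ be a subtree around that vertex.
  By \eqref{eq:Factor}, up to an infinitesimal error in total variation, the model is obtained from the one on $V \smallsetminus T$ by sampling the Markov chain on $T$ and attaching it to uniform free half-edges with the right labels.
  These attachments have bounded density with respect to uniform ones, so the joint posterior of their labels given $O^{-T}$ factorises.
  With one more random free half-edge, the same fact shows that $\pi$ can be computed from $O^{-T}$.
  Bayes' formula now gives (i).
  It also shows that the posterior on $T$ given $O$ is the one given $\cV_T$, and that the posterior behind $h$ given $O^{-u}$ is the one given $\cV_T^h$.
  This yields (ii), after doubling $C$.

  For (iii), let $X$ consist of $k$ independent samples from the law of $\rx$ given $O$.
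  Then $H(\rs,X) \geq r\log n! - O(n) + kH(\rx|O)$, whereas counting gives $H(\rs,X) \leq r\log n! + n\bE\Phi(X) + o(n)$.
  By pairwise independence, the empirical law of $X$ is the average of $\mu_v^{\otimes k}$, where $\mu_v$ is the law of $\rx_v$ given $O$.
  The entropy of such a mixture is $k$ times the average entropy, up to $O(\log k)$, since the numbers of occurrences of the values are a sufficient statistic.
  The same applies on edges.
  Divide by $kn$, let $k \to \infty$, and use $H(\rx|\rG,\ry) \leq H(\rx|O) + \theta n\log M$.

  For (iv), define $U$ by the same rule throughout the planted model.
  Then $H(U|O,\omega) \leq n\,o_\alpha(1)$.
  Let $P$ be the values at a fresh random set of density $\beta$, which we regard as known.
  By the chain rule,
  \[
    \beta n\,\psi(\theta+\beta) \leq H(P|O) \leq H(U|O,\omega) + \beta n\, H(\rx_v|O,\omega,U,v).
  \]
  Hence $H(\rx_v|O,\omega,U,v) \geq \psi(\theta) - C\beta - o_\alpha(1)/\beta$.
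  The data in (iv) are determined by $O,\omega,U,v$, and we optimise $\beta$.
\end{proof}

The messages explain why $D(x|y)$ is large.
We now turn them into a finite labelling, which can be constructed in any graph carrying the Markov chain.

\begin{prp}
  \label{prp:Markov}
  For all $M$ and $\eps>0$ there are $L_0$ and $\eta>0$ with the following property.
  Let $y \leq x$ be as above, and let $y' \leq x'$ be labellings of a graph $\tau$ in the same alphabets.
  If the law of $x'^{(L_0)}$ is within $\eta$ of that given by the Markov chain of $x$, then $D(x|y) \leq e_\tau(y') + \eps$.
\end{prp}
\begin{proof}
  Take the system of Lemma~\ref{lem:Cavity} with $\theta_0\log M \leq \eps$.
  All bounds below depend only on $M$ and $\eps$, and we allow a final error $O(\eps)$.

  \emph{Messages are local.}
  Condition on $\pi$, and on $x$ and the pins to depth $R$ behind $h$.
  Once $x_v$ is revealed at a vertex $v$ of depth $R$, the posterior of $x_h$ no longer depends on the messages entering at $v$.
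  By the inequalities of Efron--Stein and Pinsker, the mean conditional variance of $m_h$ is at most $2\sum_v I(x_h;x_v|\cV_T^h)$, summing over depth $R$.
  This variance decreases with $R$, so by (ii) it is at most $2C/R$.

  \emph{Rounding.}
  Let $1/\alpha$ be a large integer, and $t$ a global uniform variable in $[0,1]$.
  The \emph{cell} of $m_h$ records, for each label $a$ compatible with $y$, the integer
  \[ \max\bigl(\lfloor t + \alpha^{-1}\log m_h(a) \rfloor, -\alpha^{-2}\bigr). \]
  Call $a$ \emph{unlikely} if this equals $-\alpha^{-2}$.
  Flag each half-edge independently with probability $1-e^{-\alpha}$.
  Put $U_h = x_h$ if $h$ is flagged or $x_h$ is unlikely, and $U_h = \bot$ otherwise.
  Then $\bP(U_h \neq \bot) \leq \alpha + Me^{\alpha-1/\alpha}$, and we fix $\alpha$ so that the error in (iv) is at most $\eps$.

  Let $\xi$ record the positions of pins and flags.
  Let $w(v)$ list the pinned value, if any, and the cells and the $U_h$ of the half-edges at $v$.
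  From now on entropies are conditional on $\pi,t$.
  Thanks to $t$, close messages have equal cells with high probability.
  So by locality we may fix $R$ such that $H(w|(x\xi)^{(R)}) \leq \eps$.

  From $y$, the cell and $U_h$ one can sample a vector $\hat m_h$ which has, given $x_h$, exactly the law of $m_h$.
  Indeed, let $\nu$ be the law of $m_h$ in the cell, and $\nu_a$ its law there given $x_h = a$.
  If $a$ is not unlikely then $\nu_a \geq e^{-\alpha}\nu$ by (i).
  Sample from $\nu$ if $U_h = \bot$, from $\nu_a$ if $U_h = a$ is unlikely, and otherwise from $(\nu_a - e^{-\alpha}\nu)/(1-e^{-\alpha})$.

  Let $\cW_\ell$ be generated by $\cV_{B_\ell}$, $t$, and the flags and the $U_h$ on $B_\ell$.
  These algebras increase, and $\cW_\ell$ determines $y\xi w$ on $B_\ell$.
  Conversely, let $L \gg \ell$.
  Given $y\xi w$ on $B_{L-1}$, sample $\hat m$ on the half-edges entering $B_{L-2}$ and propagate it inwards.
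  Jointly with $x\xi$ on $B_{L-2}$, the families $\hat m$ and $m$ have the same law.
  By locality they have the same cells on $B_\ell$ with high probability, and then they give the same $U_h$.
  It follows that for $T \subseteq B_R$,
  \begin{equation}
    \label{eq:Sandwich}
    H(x_T|\cW_L) \leq H(x_T|y\xi w \text{ on } B_L) \leq H(x_T|y\xi w \text{ on } B_{L-1}) \leq H(x_T|\cW_\ell) + \eps.
  \end{equation}

  The sequence $H(x_o|\cW_i)$ decreases and lies in $[0,\log M]$.
  By the pigeonhole principle we may take $R \ll \ell \ll L$, bounded in terms of $M,\eps$, such that it varies by less than $\eps/|B_R|$ for $\ell-R \leq i \leq L+R$.
  Then so does $H(\partial_s x_o|\cW_i)$.
  Given $\cW_i$, the law of $x$ on $B_i$ is a product of vertex and edge factors, whence
  \[ H(x_T|\cW_i) = \sum_{v \in T} H(x_v|\cW_i) - \sum_{e \subseteq T} H(x_e|\cW_i). \]
  For $i = \ell,L$, each term is within $\eps/|B_R|$ of its translate at the root.
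  The label $\partial_s x^{(R)}$ describes $x$ on $E_s = B_{R-1}(o) \cup B_{R-1}(s)$.
  The ball $B_R$ has one more vertex, and one more edge of each direction, than the sets $E_s$, $s \in S$, taken together.
  So for $u = (y\xi w)^{(L)}$, by \eqref{eq:Sandwich}, (iv) and (iii),
  \begin{equation}
    \label{eq:Certificate}
    \Phi(x^{(R)}|u) - H(w|(x\xi)^{(R)}) \geq D(x|y) + \Phi(x|y) - O(\eps).
  \end{equation}
  By locality, this remains true when $w$ is replaced with a suitable function of $\pi$, $t$ and $x\xi$ on a ball of bounded radius.
  Fix values of $\pi,t$ for which it holds.

  \emph{Transfer to $\tau$.}
  Choose $\xi$ on $\tau$ at random, and define $w$ and $u$ from $x'\xi$ by the same local rule.
  For suitable $L_0,\eta$, inequality \eqref{eq:Certificate} holds with $x'$ on the left, since the relative alphabets are bounded.
  The labelling $ux'^{(R)}$ is determined by the graph and by $(x'\xi)^{(R)}w$.
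  Applying $h \leq \Phi$ in a planted copy of the former, we obtain
  \[ \Phi(ux'^{(R)}) \leq \Phi((x'\xi)^{(R)}w) \leq \Phi(x') + H(\xi) + H(w|(x'\xi)^{(R)}). \]
  Therefore $e_\tau(y') \geq H(\xi) - \Phi(u|y') \geq D(x|y) - O(\eps)$.
\end{proof}

\subsection{Arbitrary labellings}

For large $R$, the labelling $z^{(R)}$ is nearly Markov, but not to the precision that its alphabet requires in Proposition~\ref{prp:Markov}.
We improve the precision by changing a few edges.

\begin{lem}
  \label{lem:Descent}
  For all $L$ and $0 < \eta' \leq \eta$ there is $L'$ such that whenever $K_{L'}(x) \leq \eta$ in $\sigma$, there is $\tau \in \Sigma(x)$ in which $K_L(x) \leq \eta'$, with
  \[ \dist(\sigma,\tau) \leq 10\sqrt{r\eta}, \qquad h(\tau,x) \geq h(\sigma,x). \]
\end{lem}
\begin{proof}
  It is enough, given $\ell$ and $\nu$, to pass from $K_{L'} \leq 2\nu$ for some large $L'$ to $K_\ell \leq \nu$, at distance $4\sqrt{r\nu}$ and without decreasing $h$.
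  We then use $\nu = \eta/2,\eta/4,\ldots$ in turn.

  Assume $K_\ell > \nu$.
  Let $\alpha,\beta$ be the configurations of $x$ to depth $\ell$ behind the two halves of an $s$-edge.
  Adding the $2r$ branches of a ball one at a time in the chain rule gives $K_\ell \leq 2\sum_{s} I(\alpha;\beta|\partial_s x)$.
  Remove each edge independently with a small probability $\eps = \eps(\ell)$, leaving $G$.
  For the removed edges compute $\alpha,\beta$ in $G$ instead.
  Let $q_s$ be their joint law, and $J$ the corresponding sum of mutual informations.
  With probability at least $1/2$, independently of $x$, neither configuration is truncated.
  Hence $J \geq \nu/4$.

  Let $q'_s$ have the same marginals as $q_s$, with $\alpha,\beta$ independent given $\partial_s x$.
  For each pair $(\alpha,\beta)$ which is more frequent under $q_s$ than under $q_s'$, release the surplus of removed edges, chosen uniformly.
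  Put back the others, and match the released half-edges uniformly subject to obtaining $q'_s$.
  By Pinsker's inequality, the resulting graph $\sigma'$ is within $\eps\sqrt{rJ}$ of $\sigma$.

  Let $\Omega$ and $\Omega'$ be the sets of completions of $G$ with statistics $q$ and $q'$.
  Then $|\Omega'|/|\Omega| = e^{n\eps J + o(n)}$.
  The permutations of free half-edges which preserve directions and configurations act transitively on both, so the relation ``$\sigma'$ is a possible outcome from $\sigma$'' is biregular.
  For a generic outcome, $\delta(\sigma'/Gx) \geq \delta(\sigma/Gx) + \eps J$.
  The set of removed tails had the largest possible dimension over $\sigma x$, whence
  \begin{equation}
    \label{eq:Gain}
    h(\sigma',x) \geq h(\sigma,x) + \eps J.
  \end{equation}

  Exploring a ball of $\sigma'$ shows that, almost surely, the law of $x^{(i)}$ in $\sigma'$ is determined by the law of $x^{(i+2\ell)}$ in $\sigma$.
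  We may therefore compute it starting from a planted copy of $x^{(i+2\ell)}$, for which $h = \Phi(x^{(i+2\ell)})$.
  There \eqref{eq:Gain} and $h \leq \Phi$ give
  \[ K_i(\sigma',x) \leq K_{i+2\ell}(\sigma,x) - \eps J. \]
  Repeat as long as $K_\ell > \nu$.
  If $L'$ is large enough, the sum of the gains $\eps J$ is at most $2\nu$ and we stop within $8/\eps$ steps.
  The total distance is at most $\sum \eps\sqrt{rJ} \leq 2\sqrt{r/\nu}\sum \eps J \leq 4\sqrt{r\nu}$.
\end{proof}

Limits in $j$ are taken along a fixed non-principal ultra-filter, and ``most $j$'' refers to it.

\begin{thm}
  \label{thm:Plant}
  Let $y_j$ be labellings of graphs $\sigma_j$, of bounded deficiency, and let $z_j$ be vertex colourings in a fixed alphabet.
  Assume one of the following.
  \begin{enumerate}
  \item Nothing depends on $j$, and $y$ is a function of $z$.
  \item $e(y_j) \to 0$, and $H(z_j^{(R)}|\partial_s y_j) - H(z_j^{(R)}|y_j^{(L)}) \to 0$ for all $R,L,s$.
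  \end{enumerate}
  Then $\limsup_R \lim_j D(y_jz_j^{(R)}|y_j) \leq \lim_j e(y_j)$.
\end{thm}
\begin{proof}
  We omit the index $j$.
  Let $\cS_t$ consist of the pairs $(\sigma',z')$ such that $\sigma' \in \Sigma(y)$, $e_{\sigma'}(y) \leq e_\sigma(y) + 1/t$, and the law of $(yz')^{(t)}$ in $\sigma'$ is within $1/t$ of that of $(yz)^{(t)}$ in $\sigma$.

  There are positive $\eta_R \to 0$ such that for every $L'$, for all large $t$ and most $j$, we have $K_{L'}(yz'^{(R)}) \leq \eta_R$ throughout $\cS_t$.
  In case (i), this is because $\Phi(z^{(R)})$ decreases to a finite limit.
  In case (ii), the sequence $\lim_j \Phi(z^{(R)}|y)$ is decreasing and non-negative, is unchanged if $y$ is replaced with $y^{(L')}$, and
  \[ K_{L'}(yz'^{(R)}) = K_{L'}(y) + \Phi(z'^{(R)}|y) - \Phi(z'^{(R+L')}|y^{(L')}). \]
  The first term is at most $e_{\sigma'}(y)$, and the others are uniformly continuous in the law.

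  The numbers $h_t = \lim_j \sup_{\cS_t} [h(\sigma',yz') - \Phi(y)]$ are bounded, and decrease to some $h_\infty$.
  Given $\eps$, fix $t > 1/\eps$ with $h_t < h_\infty + \eps$, and let $R$ be large.
  Proposition~\ref{prp:Markov} prescribes a precision for the alphabet of $z^{(R)}$.
  Lemma~\ref{lem:Descent} gives a radius $L'$ which allows us to reach this precision from $\eta_R$.
  Take $t'$ larger still.
  For most $j$ we may choose $(\sigma',z') \in \cS_{t'}$ with $h(\sigma',yz') > \Phi(y) + h_\infty - \eps$, and apply Lemma~\ref{lem:Descent} to $yz'^{(R)}$.
  We obtain $\tau$ within $10\sqrt{r\eta_R}$ of $\sigma'$ such that
  \[ h(\tau,yz') \geq h(\sigma',yz'), \qquad D(yz^{(R)}|y) \leq e_\tau(y) + \eps. \]

  It remains to bound $e_\tau(y)$.
  Let $G = \sigma' \cap \tau$, and let $y^+$ be $y$ joined with the marks of $G$, whose entropy is $o_R(1)$.
  Let $\sigma''$ be generic in $\Sigma(G,y^+)$ over all of the above.
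  By Lemma~\ref{lem:Rematch}, $e_{\sigma''}(y) \leq e_{\sigma'}(y) + o_R(1)$.
  Since $\sigma''$ is close to $\sigma'$, it follows that $(\sigma'',z') \in \cS_t$.
  Expanding dimensions over $Gy^+z'$ now gives
  \[ \kappa(\tau/G,y^+) \leq h(\sigma'',y^+z') - h(\tau,y^+z') \leq 2\eps + o_R(1). \]
  By Lemma~\ref{lem:Rematch} again, $e_\tau(y) \leq e_\sigma(y) + 3\eps + o_R(1)$.
\end{proof}

\begin{cor}
  \label{cor:Generic}
  Let $A$ be a tower with $e(a_j) \to 0$, let $x,z$ be labellings of the same graph, and $\eps > 0$.
  In some graph of any prescribed infinite size there are $A^\circ,x^\circ,z^\circ$ with the same process, such that $d(x^\circ) \leq e(x) + \eps$ and, along a subsequence, $d(a_j^\circ) \to 0$.
\end{cor}
\begin{proof}
  We may assume that $\sum 2^je(a_j) < \eps$.
  Given $k$, for large $R$ some planted copy of $(a_kxz)^{(R)}$ satisfies $d(x^\circ) + \sum_{j \leq k} 2^jd(a_j^\circ) \leq e(x) + \eps$, by Theorem~\ref{thm:Plant} and \eqref{eq:D}.
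  Conclude by saturation.
\end{proof}

Conversely, beneath a labelling of small excess, the planted copy accounts for all the excess.

\begin{lem}
  \label{lem:Upper}
  For all $M$ and $\eps > 0$ there is $\eta > 0$ with the following property.
  Let $y \leq x$ be labellings of $\sigma$ with $e(x) \leq \eta$.
  Let $y^\circ \leq x^\circ$ have the same law, in a graph of the same size, with $d(x^\circ) \leq \eta$.
  Then every labelling $z$ of $\sigma$ with at most $M$ values satisfies
  \[ \delta(z/\sigma y) - \Phi(z|y) \leq d(y^\circ) + \eps. \]
\end{lem}
\begin{proof}
  Choose $w \geq y$ with $e(w) \leq \eta$, independent from $z$ over $\sigma y$.
  By \eqref{eq:Chain},
  \[ e(wz) \leq \eta + \Phi(z|w) - \delta(z/\sigma y) \leq \eta + \log M. \]
  By Theorem~\ref{thm:Plant}, some planted copy of some $(xwz)^{(R)}$, of the same size and denoted by an index $1$, satisfies $d(w_1z_1) + d(x_1)/\sqrt\eta \leq e(wz) + 2\sqrt\eta$.
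  Thus $d(x_1) = O_M(\sqrt\eta)$, and
  \[ \delta(z_1/\sigma_1y_1) \geq \delta(z_1/\sigma_1w_1) \geq \Phi(z|w) - d(w_1z_1) \geq \delta(z/\sigma y) - 3\sqrt\eta. \]
  By Lemma~\ref{lem:Near} we may assume that $x_1 = x^\circ$ a.e.\ and that their graphs are at distance $O_M(\eta^{1/4})$.
  Carry over all the labellings which have the law of $z_1$ jointly with $y_1$, correcting them on the edges that differ.
  This changes $\Phi(z|y)$, and the normalised logarithm of their number, by $o_\eta(1)$.
  We conclude since $e(y^\circ) \leq d(y^\circ)$.
\end{proof}

\begin{cor}
  \label{cor:Invariance}
  Let $A$ and $A'$ be towers with the same process, and assume that $e(a_j) \to 0$.
  If $y \leq a_i$ corresponds to $y' \leq a_i'$, then $e(y) \leq e(y')$.
\end{cor}
\begin{proof}
  Fix $z$ and $\eps$, and take $j$ large.
  Some planted copy of some $a_j'^{(R)}$ has $d(y^\circ) \leq e(y') + \eps$ and $d(a_j^\circ) = K_R(a_j) \leq e(a_j)$.
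  Apply Lemma~\ref{lem:Upper} with $x = a_j$.
\end{proof}

\section{Extensions of closed towers}
\label{sec:Ext}

In this section we fix a closed tower $A'$ and a colouring $z'$ of the same graph, with the associated $p_R$, $f_R$ and $f = f(z'|A')$.
We wish to reproduce $z'$ over every closed tower with the same process.

\subsection{Independent copies}

\begin{lem}
  \label{lem:Copies}
  Let $A$ be a tower in $\sigma$ with the process of $A'$, such that $d(a_j) \to 0$.
  Let $C \supseteq A$ be a countable set of colourings.
  For every $k$ there is $z = (z_1,\dots,z_k)$ such that each $z^{(R)}$ has conditional law $p_R^{\otimes k}$ given $C$.
\end{lem}
\begin{proof}
  By induction, enlarging $C$, we may assume $k = 1$.
  Fix $R$.
  For $j \geq R$, $t > 0$ and $\tau \in \Sigma(a_j)$, consider the graphs $\tau'$ within $t$ of $\tau$ and the colourings $z$ such that the law of $(a_jz)^{(j)}$ in $\tau'$ is within $1/j$ of that of $(a_j'z')^{(j)}$.
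  For each such pair let $\zeta(v)$ be the indicator vector of $z^{(R)}(v)$, computed in $\tau'$, minus $\bE[p_R|a_j](v)$.
  Let $Z_t(\tau) \subseteq L^2(V^2)$ be the convex hull of the kernels $\langle \zeta(v),\zeta(v') \rangle$.
  By Theorem~\ref{thm:Plant} and Lemma~\ref{lem:Near}, for large $j$ it is non-empty for almost every $\tau$.
  Let $m_t(\tau)$ be its point of least norm, and $N(t) = \lim_j \bE\|m_t\|^2$.
  As $t \to 0$, $N(t)$ increases to some $N$.
  We claim that $N = 0$.

  Otherwise fix $t$ with $N(3t) > 0.99N$, and let $m = m_{t'}$ for some $t' < t$.
  Group the tails into blocks according to direction and label.
  Let each tail, at rate one, exchange its head with a uniform tail of its block, and let $\tilde\tau$ be the result at time $t/4r$.
  Almost surely both $m(\tau)$ and $m(\tilde\tau)$ lie in $Z_{3t}(\tau)$.
  Every point $g$ of this set satisfies $\|g - m_{3t}\|^2 \leq \|g\|^2 - \|m_{3t}\|^2$, so $\lim_j \bE\|m(\tau) - m(\tilde\tau)\|^2 \leq N/25$.

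  Decompose $m$ under the product of the symmetric groups of the blocks.
  The \emph{degree} of an irreducible representation is the sum over the blocks of $b - \lambda_1$, where $b$ is the size of the block and $\lambda$ its partition.
  The sum of all transpositions acts by $\sum_i \lambda_i(\lambda_i - 2i + 1)/2 \leq b(\lambda_1 - 1)/2$ (see \cite{DS}), so the rate of decay under our walk is at least the degree.
  Hence the components of $m$ of degree at most $4r/t$ have squared norm at least $N/2$.

  Let $G$ retain each edge of $\tau$ independently with probability $\rho = 1/4r$.
  The operator which resamples $\tau$ given $G$ is positive and central.
  By Young's rule, a representation of degree $i$ has a non-zero vector fixed by all permutations which fix some $i$ tails, so the operator acts on it by at least $\rho^i$.
  Thus
  \begin{equation}
    \label{eq:Spectral}
    \lim_j \bE\bigl\langle m(\tau), \bE[m|G] \bigr\rangle \geq \rho^{4r/t}N/2,
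  \end{equation}
  whatever the value of $t'$.

  On the other hand, $G$ is subcritical, and $m$ is equivariant under the permutations of $V$ which preserve $a_j$.
  So for $v,v'$ in distinct components, $\bE[m|G](v,v')$ is a bounded function of the isomorphism types of their rooted labelled components.
  All but $o_L(1)$ of the vertices have a component of radius less than $L$.
  For each $\zeta$ involved in $m(\tau)$, the conditional expectation of $\zeta$ given $a_j^{(L)}$ has $L^1$ norm $o_j(1) + O_L(t')$, by martingale convergence.
  Conditioning also on which nearby edges are retained changes nothing, as they were chosen independently of $\zeta$.
  So the left side of \eqref{eq:Spectral} is $o_L(1) + O_L(t')$.
  Taking $L$ large and then $t'$ small proves the claim.

  By Lemma~\ref{lem:Near}, for most $j$ the set $Z_{2t}(\sigma)$ contains a point $m$ of arbitrarily small norm.
  For $W \subseteq V$, the number $\langle m,1_W \otimes 1_W \rangle$ is an average of $|\int_W \zeta|^2$.
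  Hence one $\zeta$ makes these integrals small for any finitely many given sets $W$.
  Let $t \to 0$ and $j,R \to \infty$, and use saturation.
\end{proof}

\subsection{The extension property}

A closed tower may have positive deficiency, in which case concentration of measure says nothing about it.
We reach it by enlarging a subgraph on which the required colourings exist.

\begin{thm}
  \label{thm:Extension}
  Let $A$ be a closed tower in $\sigma$ with the process of $A'$.
  For every $k$ there is $z = (z_1,\dots,z_k)$ such that each $z^{(R)}$ has conditional law $p_R^{\otimes k}$ given $A$, and $\delta(z/\sigma A) \geq kf$.
\end{thm}
\begin{proof}
  For $G \subseteq \sigma$ put $c_R(G) = \sum_{s \in S} \int_{(v,s) \notin G} H(\partial_s p_R(v))\,dv$.
  Call $G$ \emph{good} if for all $k,R$ and every countable set of colourings $C \supseteq A$ there is a labelling $\zeta$ of $G$, with conditional law $p_R^{\otimes k}$ given $C$, such that
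  \[ \delta(\zeta/\sigma C) \geq k(f + c_R(G)). \]
  By saturation this is equivalent to the conjunction of the following conditions.
  \begin{quote}
    $(*)_{k,R,m}$: For each colouring $w$ with $m$ colours there are at least $\exp n[k(f + c_R(G)) - 1/m]$ functions $\zeta$ which are consistent along all but $n/m$ edges of $G$, and for which the law of $(\zeta,w)$ is within $1/m$ of the one prescribed by $p_R^{\otimes k}$.
  \end{quote}
  So goodness is type-definable.
  The empty graph is good, as we see by choosing the values $\zeta(v)$ independently.
  There is therefore a good $G$ of maximal measure.
  If it contains almost all of $\sigma$, then we conclude by letting $R \to \infty$.

  Assume instead that $\beta n$ edges are missing, with $\beta > 0$.
  Choose labellings $b_j \geq a_j$ of $\sigma$ which mark $G$, with $e(b_j) \leq 1/j$ and $d(b_j) \leq C_0$ for a constant $C_0$.

  \smallskip\noindent
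  \emph{Claim 1.
  For all $k,R,\eps$ and most $j$, almost every $\tau \in \Sigma(G,b_j)$ has at least $e^{n(kf-\eps)}$ colourings $z$ for which the law of $b_jz^{(R)}$ is within $\eps$ of the one prescribed by $p_R^{\otimes k}$.}

  To lighten notation take $k = 1$; the general case is the same.
  For each $j$ apply Corollary~\ref{cor:Generic} to $A$ and $b_j$, obtaining $d(b_j^\circ) \leq 2/j$.
  Then apply Lemma~\ref{lem:Copies}, with all the $b_j^{\circ(L)}$ in $C$, obtaining $z_j^\circ$.
  This sequence satisfies hypothesis (ii) of Theorem~\ref{thm:Plant}.

  Let $\eps'$ be small in terms of $R,\eps$, and choose $R_1 \geq R$ with $f_{R_1} < f + \eps'$.
  Let $\eta \leq \eps'$ be given by Lemma~\ref{lem:Upper} for $\eps'$ and the alphabet of $z'^{(R_1)}$.
  Choose $R_2 \geq R_1$ with $f_{R_2} < f + \eta$ such that $D(b_j^\circ z_j^{\circ(R_2)}|b_j^\circ) < \eta$ for most $j$.

  Write $b = b_j$, take $\zeta$ from the definition of goodness for $R_2$ and $C = A \cup \{b\}$, and put $x = b\zeta$.
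  It has the law of $b^\circ z^{\circ(R_2)}$.
  The marginals of $p_{R_2}$ agree along almost every edge of $\sigma$.
  So after a null change, each label of $x$ occurs equally often on free tails and on free heads.
  Let $\tau^*$ be generic in $\Sigma(G,x)$.
  It is admissible, and in it $\zeta = z^{(R_2)}$ for some $z$.
  By \eqref{eq:Excess} and the chain rule, for most $j$,
  \[
    e_{\tau^*}(x) \leq e_G(x) \leq e_G(b) + \Phi(x|b) + c_G(x|b) - \delta(x/Gb) \leq f_{R_2} - f + o_j(1) \leq \eta.
  \]
  Lemma~\ref{lem:Upper}, applied with a planted copy of $x$, gives $\delta(z/\tau^*b) \leq f + 3\eps'$.
  On the other hand \eqref{eq:Exchange} gives
  \[ 0 \leq \kappa(\tau^*/G,b) \leq \delta(z/\tau^*b) - f + o_j(1). \]
  Thus $\tau^*$ has enough colourings, and $\kappa(\tau^*/G,b) \leq 4\eps'$.
  The claim follows by Lemma~\ref{lem:Near}.

  \smallskip\noindent
  \emph{Claim 2.
  There is $c > 0$, independent of $j$, such that with probability at least $c$, a uniform $\tau \in \Sigma(G,b_j)$ shares $cn$ edges outside $G$ with a conjugate of $\sigma$ over $Gb_j$.}

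  By saturation it is enough to treat one definable set $E \subseteq \Sigma(G,b_j)$ containing $\sigma$.
  Its density is at least $e^{-(C_0+1)n}$.
  View a uniform member of $E$ as a function from free tails to free heads.
  Compare it with the product measure under which each tail picks a uniform head in its block.
  Since $i^i/i! \leq e^i$, the relative entropy is at most $C_1n$, where $C_1 = C_0 + 1 + r$.
  Split each block into $q$ nearly equal parts.
  By superadditivity, on some set $P$ made of one part from each block, the relative entropy is at most $C_1n/q$.

  Expose the member of $E$ and $\tau$ on $P$, one tail at a time, with a maximal coupling at each step.
  Two laws at relative entropy $u$ overlap by at least $e^{-u}/2$ (the Bretagnolle--Huber inequality), and the conditional law for $\tau$ is within $1/q$ of uniform.
  By Jensen's inequality the expected proportion of agreements on $P$ is at least $e^{-C_1/\beta}/2 - 1/q$.
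  A large fixed $q$ proves the claim.

  \smallskip\noindent
  \emph{Claim 3.
  Given $k,R,m$, there are $k',\eps$ such that the following holds for large $j$.
  If $d_\tau(b_j) \leq C_0$ and $\tau$ satisfies the conclusion of Claim 1 for $k',R,\eps$, then $G' = \sigma \cap \tau$ satisfies $(*)_{k,R,m}$.}

  Grouping coordinates, we may take $k = 1$.
  We choose $k'$ large, then $\eps$ small, then $j$ large.
  Given $w$, let $b^+$ be the join of $b_j$, $w$ and the marks of $G'$.
  Then $\kappa(\tau/G',b^+) \leq d_\tau(b^+)$ is bounded independently of $k'$ and $j$.
  Take $z$ generic among the colourings of Claim 1, and put $\zeta = (\zeta_1,\dots,\zeta_{k'}) = z^{(R)}$.

  Given $\partial_s b_j$, the labels $\partial_s\zeta_i$ are as close as we like to being i.i.d.
  Now if $W$ has law $\mu^{\otimes k'}$ and $F$ is any event, then $\bP(F)H(W|F) \geq \bP(F)k'H(\mu) - O(\sqrt{k'})$, because $\log\mu^{\otimes k'}(W)$ has variance $O(k')$.
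  Taking for $F$ the event that the edge is not in $G'$, we obtain $c_{G'}(b^+\zeta|b^+) \geq k'c_R(G') - o(k')$.
  By \eqref{eq:Exchange},
  \[ \sum_i \delta(\zeta_i/G'b^+) \geq k'(f + c_R(G')) - o(k'). \]
  The summands are bounded, and $\sum_i I(\zeta_i;w|b_j) \leq \log m + 1$.
  So some $\zeta_i$ is nearly independent from $w$ given $b_j$, and has dimension greater than $f + c_R(G') - 1/m$.
  It lies in the definable set counted by $(*)_{1,R,m}$, which proves the claim.

  \smallskip
  Take finitely many of the conditions $(*)$.
  For a suitable $j$, Claims 1 and 2 give a generic $\tau \in \Sigma(G,b_j)$ which has the colourings that Claim 3 requires and which, after conjugation, shares $cn$ edges outside $G$ with $\sigma$.
  By genericity $d_\tau(b_j) \leq d_\sigma(b_j)$.
  So $\sigma \cap \tau$ satisfies these conditions.
  By saturation some good subgraph has $cn$ more edges than $G$, a contradiction.
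\end{proof}

\section{Types and the limit theory}
\label{sec:Types}

\subsection{Types of closed towers}

\begin{thm}
  \label{thm:Types}
  Let $A$ and $A'$ be closed towers in $\sigma$ and $\sigma'$ with the same process, and let $g$ be a map from the alphabet of $a_0$ to $[0,1]^k$.
  Then $g(a_0)$ in $\cM_\sigma$ and $g(a_0')$ in $\cM_{\sigma'}$ have the same type.
\end{thm}
\begin{proof}
  The process determines the values of quantifier-free formulae, and random variables with finitely many values are dense.
  By induction on formulae it is therefore enough to prove the following: if $B$ is a closed tower in $\sigma$ with $b_0 \geq a_0$, then there is a closed tower $B'$ in $\sigma'$ such that $a_0'B'$ has the process of $a_0B$.

  Fix $i$.
  Theorem~\ref{thm:Extension} gives $b_i'$ such that $A'b_i'$ has the process of $Ab_i$ and $\delta(b_i'/\sigma'A') \geq f(b_i|A)$.
  By \eqref{eq:Chain}, if $j_R$ grows fast enough then the tower $(a'_{j_R}b_i'^{(R)})_R$ is closed, with deficiencies eventually at most $C_0 = \sup_j d(a_j') + 1$.
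  By Corollary~\ref{cor:Invariance}, for every $l \leq i$ the labelling $b'_l \leq b_i'$ corresponding to $b_l$ satisfies $e(b_l') \leq e(b_l)$.
  Consequently $d(b_l') \leq e(b_l) + C_0$.
  These conditions are type-definable and do not depend on $i$, so saturation gives $B'$.
\end{proof}

\begin{cor}
  \label{cor:Uniform}
  For every formula $\varphi$ and $\eps > 0$ there is $\eta > 0$ with the following property.
  If labellings $u$ of $\sigma$ and $u'$ of $\sigma'$ have the same law and excess at most $\eta$, then $|\varphi(g(u)) - \varphi(g(u'))| \leq \eps$ for every map $g$.
\end{cor}
\begin{proof}
  Extend each to a closed tower.
  By Corollary~\ref{cor:Generic} and Theorem~\ref{thm:Types} we may assume, without changing the values of $\varphi$, that the graphs have the same size and $d(u),d(u') \leq 2\eta$.
  Now use Lemma~\ref{lem:Near} and the uniform continuity of $\varphi$ in the graph.
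\end{proof}

Notice that $\eta$ depends neither on the alphabet nor on the deficiency.

\subsection{Convergence and decidability}

\begin{thm}
  \label{thm:Decidable}
  For random permutations, and for random $r$-regular graphs with $r \geq 3$ and $n$ even, the value of every sentence converges in probability to a constant.
  This constant is computable, uniformly in the sentence.
\end{thm}
\begin{proof}
  For infinite $n$, almost every $\sigma$ has $h(\sigma) = 0$, so the trivial labelling has excess zero.
  By Corollary~\ref{cor:Uniform}, a sentence $\varphi$ takes the same value almost surely, for all infinite $n$.
  Taking for $\fU$ an ultra-power of $V_{\omega+\omega}$ gives convergence in probability.

  Let $E_n$ be the expected value of $\varphi$ on $n$ points, and $\eps > 0$ rational.
  We have shown that $|E_n - E_{n'}| < \eps$ for all infinite $n,n'$ in every $\aleph_1$-saturated model of $ZC$.
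  By compactness and completeness there is a numeral $N$ such that $ZC$ proves this inequality for all $n,n' \geq N$.
  Search for such a proof.
  Its conclusion is true, since $V_{\omega+\omega} \vDash ZC$, so $E_N$ is within $\eps$ of the limit.
  Finally, $E_N$ can be computed to any precision, since the quantifiers now range over cubes of finite dimension and the connectives are Lipschitz.

  For regular graphs, take $r$ independent uniform perfect matchings and orient their edges at random.
  Let $\sigma_s$ send the initial vertices of the $s$th matching to their partners, and the terminal vertices to the initial ones by a uniform bijection.
  Let $x$ mark the edges of the matchings.
  Then $(\sigma,x)$ is uniform on a set of size $n!^r$, and almost surely $x$ is uniform on $2^r$ values.
  Thus $\Phi(x) = 0$ and $d(x) = 0$.
  The preceding arguments apply to formulae with $x$ as a parameter, and the averaging operator of the union of the matchings is definable from $x$.
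  This union is a simple graph with probability bounded away from zero, and conditioned on that event it is contiguous to the uniform $r$-regular graph \cite[Section~4]{Wor}.
  So the latter has the same limits.
\end{proof}

\subsection{Reduction to existential formulae}

The \emph{existential type} of a tuple is the list of the values at it of the formulae $\inf_{\bar Y}\psi$, with $\psi$ quantifier-free.

\begin{thm}
  \label{thm:Existential}
  Tuples in $\cM_\sigma$ and $\cM_{\sigma'}$ which have the same existential type have the same type.
  In particular, modulo $T_r$ every formula is a uniform limit of continuous combinations of existential formulae.
\end{thm}
\begin{proof}
  Rounding the tuples at thresholds which are not atoms of their laws, we reduce to colourings $x,x'$.
  By saturation, any countable family of colourings of one graph then has a copy in the other, with the same process jointly with $x$ and $x'$.
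  Copying a closed tower above $x'$, we obtain $e(x') \leq e(x)$ by Corollary~\ref{cor:Invariance}.

  Let $B$ be a closed tower above $x$.
  Choose $b \geq x$ with $d(b) \leq d^*(x) + \eta$, independent from $B$ over $\sigma x$.
  Then $e(b) \leq \eta$, and by \eqref{eq:Chain},
  \[ f(b|B) \geq \delta(b/\sigma x) \geq \Phi(b|x) + e(x) - \eta. \]
  By Theorem~\ref{thm:Extension} and saturation, $\sigma$ carries infinitely many copies of $b$ whose processes are conditionally i.i.d.\ given $B$.
  Copy them, along with $B$, to $\sigma'$.
  The copy $B'$ need not be closed.
  Choose a tower $C'$ which contains it, with $e(c_j') \to 0$.
  The copies of $b$ are asymptotically independent, given $B'$, from each fixed colouring.
  So by saturation there is $b'$ whose process has the same conditional law given $C'$ as that of $b$ given $B$.

  Apply Corollary~\ref{cor:Generic} to $C',x',b'$.
  In some graph $\sigma^\circ$ we obtain a closed tower $C^\circ$, with $d(x^\circ) \leq e(x) + \eta$ and $f(b^\circ|C^\circ) = f(b|B)$.
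  By Theorem~\ref{thm:Extension} we may replace $b^\circ$ so that $\delta(b^\circ/\sigma^\circ x^\circ) \geq f(b|B)$.
  Then
  \[ d(b^\circ) = d(x^\circ) + \Phi(b|x) - \delta(b^\circ/\sigma^\circ x^\circ) \leq 2\eta. \]
  Corollary~\ref{cor:Uniform}, applied to $b$ and $b^\circ$, shows that a given formula has nearly the same value at $x$ and at $x^\circ$.
  Applied to $c_j'$ and $c_j^\circ$, it shows that the values at $x'$ and $x^\circ$ are equal.
  Let $\eta \to 0$.
  The last assertion follows by the Stone--Weierstrass Theorem.
\end{proof}

\section{Stability}
\label{sec:Stable}

The dimension associated to our predimension is
\[ \Delta(x) = \Phi(x) - e(x) = h(\sigma,x) + d^*(x). \]
By the second expression it is monotone.
The next lemma plays the part of submodularity.

\begin{lem}
  \label{lem:Submodular}
  If $a \leq u$, $a \leq u'$ and $\eta > 0$, then for large $R$,
  \[ \Phi\bigl((uu')^{(R)}\bigr) + \Delta(a) \leq \Phi(u) + \Phi(u') + \eta. \]
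\end{lem}
\begin{proof}
  By Theorem~\ref{thm:Plant}, in some planted copy of $(uu')^{(R)}$ we have $h(uu') = \Phi((uu')^{(R)})$ and $h(a) \geq \Delta(a) - \eta$, where $\Delta(a)$ is computed in the original graph.
  By Fact~\ref{fct:Dim}, $h(uu') + h(a) \leq h(u) + h(u') \leq \Phi(u) + \Phi(u')$.
\end{proof}

\begin{thm}
  \label{thm:Stable}
  For every admissible graph $\sigma$, the theory of $\cM_\sigma$ is stable.
  In particular $T_r$ is stable, as is the limit theory of random $r$-regular graphs.
\end{thm}
\begin{proof}
  Assume not.
  By the order property \cite{BU}, saturation and rounding, there are a formula $\varphi$, $\eps > 0$, and colourings $x_i$, $i \in \mathbb N$, in a common alphabet (viewed as tuples of random variables) such that
  \[ |\varphi(x_i,x_j) - \varphi(x_j,x_i)| \geq 2\eps \qquad (i<j). \]
  We may assume the sequence indiscernible over $\sigma$ in the sense of $\fU$.
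  Let $4\eta$ be the constant given by Corollary~\ref{cor:Uniform}.

  The numbers $t_m = \Delta(x_0\cdots x_m) - \Delta(x_0\cdots x_{m-1})$ are non-negative, so $t_m - t_{m+1} \leq \eta$ for some $m$.
  Put $a = x_0\cdots x_{m-1}$, and renumber the remaining terms from zero.
  By indiscernibility,
  \begin{equation}
    \label{eq:Indep}
    \Delta(ax_0) + \Delta(ax_1) - \Delta(a) - \Delta(ax_0x_1) \leq \eta.
  \end{equation}

  Choose $u_0 \geq ax_0$ with $d(u_0) \leq d^*(ax_0) + \eta$, and put $c = \delta(u_0/\sigma ax_0)$.
  Choose successively $u_i$, $i \geq 0$, such that $u_ix_i$ is conjugate to this pair over $\sigma a$, and $u_i$ has dimension $c$ over $\sigma$, $a$, all the $x_j$ and the preceding $u_j$.
  These conditions are type-definable and pass to subsequences, so we may take $(u_i)$ indiscernible over $\sigma a$ as well.
  Then
  \[ \Phi(u_i) \leq \Delta(ax_i) + c + \eta, \qquad \Delta\bigl((u_0u_1)^{(R)}\bigr) \geq \Delta(ax_0x_1) + 2c. \]
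  Together with Lemma~\ref{lem:Submodular} and \eqref{eq:Indep}, this gives for large $R$
  \[ e\bigl((u_0u_1)^{(R)}\bigr) \leq \Phi(u_0) + \Phi(u_1) - \Delta(a) + \eta - \Delta(ax_0x_1) - 2c \leq 4\eta. \]

  The joint law of the random variables $u_i^{(R)}$ is invariant under passing to subsequences.
  By the theorem of Ryll-Nardzewski \cite{RN}, or equally by the stability of random variables \cite{BY}, it is invariant under permutations.
  So $(u_0u_1)^{(R)}$ and $(u_1u_0)^{(R)}$ have the same law, and both have excess at most $4\eta$.
  Corollary~\ref{cor:Uniform} gives $|\varphi(x_0,x_1) - \varphi(x_1,x_0)| \leq \eps$, a contradiction.

  The limit theory of regular graphs is that of a reduct of some $\cM_\sigma$ with parameters, by the proof of Theorem~\ref{thm:Decidable}, so it is stable too.
\end{proof}

\begin{cor}
  \label{cor:Ladders}
  For every formula $\varphi(\bar X,\bar Y)$ and all $\eps,C > 0$ there is $k$ with the following property.
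  For large finite $n$ and uniform $\sigma$, the probability that $\cM_\sigma$ contains tuples $\bar X_i,\bar Y_i$, $i<k$, with $|\varphi(\bar X_i,\bar Y_j) - \varphi(\bar X_j,\bar Y_i)| \geq \eps$ for all $i<j$, is at most $e^{-Cn}$.
\end{cor}
\begin{proof}
  Otherwise, in an ultra-power of $V_{\omega+\omega}$, for each $k$ there are an infinite $n$ and a graph $\sigma$ with $h(\sigma) \geq -C$ which contains such tuples.
  By saturation one graph does so for all $k$, contradicting Theorem~\ref{thm:Stable}.
\end{proof}

\begin{qst}
  For random variables alone, forking independence is conditional independence \cite{BY}.
  In $T_r$, over a model, is it the conjunction of the conditional independence of the algebraic closures and the additivity of $\Delta$?
\end{qst}

\begin{thebibliography}{CKPZ}

\bibitem[AC]{AC} D.~Achlioptas and A.~Coja-Oghlan, \emph{Algorithmic barriers from phase transitions}, Proc.\ 49th FOCS (2008).

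\bibitem[AB]{AB} D.~Aldous and A.~Bandyopadhyay, \emph{A survey of max-type recursive distributional equations}, Ann.\ Appl.\ Probab.\ \textbf{15} (2005).

\bibitem[AL]{AL} P.~M. Aronow and P.~Lopatto, \emph{Maximum cut and maximum bisection in random regular graphs}, arXiv:2609.19057.

\bibitem[BBS]{BBS} Á.~Backhausz, C.~Bordenave and B.~Szegedy, \emph{Typicality and entropy of processes on infinite trees}, arXiv:2102.02653.

\bibitem[BS]{BS} J.~T. Baldwin and S.~Shelah, \emph{Randomness and semigenericity}, Trans.\ Amer.\ Math.\ Soc.\ \textbf{349} (1997).

\bibitem[BGT]{BGT} M.~Bayati, D.~Gamarnik and P.~Tetali, \emph{Combinatorial approach to the interpolation method and scaling limits in sparse random graphs}, Ann.\ Probab.\ \textbf{41} (2013).

\bibitem[BZ]{BZ} M.~Benedikt and M.~Zhukovskii, \emph{A logical approach to concentration}, arXiv:2602.17752.

\bibitem[Ben]{BY} I.~Ben Yaacov, \emph{On theories of random variables}, Israel J.\ Math.\ \textbf{194} (2013), arXiv:0901.1584.

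\bibitem[BU]{BU} I.~Ben Yaacov and A.~Usvyatsov, \emph{Continuous first order logic and local stability}, Trans.\ Amer.\ Math.\ Soc.\ \textbf{362} (2010).

\bibitem[BHI]{BHI} A.~Berenstein, C.~W. Henson and T.~Ibarlucía, \emph{Existentially closed measure-preserving actions of free groups}, Fund.\ Math.\ \textbf{264} (2024).

\bibitem[Bow]{Bow} L.~Bowen, \emph{The ergodic theory of free group actions: entropy and the $f$-invariant}, Groups Geom.\ Dyn.\ \textbf{4} (2010), arXiv:0902.0174.

\bibitem[Cha]{Cha} S.~Chatterjee, \emph{Superconcentration and related topics}, Springer, 2014.

\bibitem[CM]{CM} H.-B. Chen and J.-C. Mourrat, \emph{Free energy of non-convex multi-species spherical spin glasses}, arXiv:2609.32710.

\bibitem[CKPZ]{CKPZ} A.~Coja-Oghlan, F.~Krzakala, W.~Perkins and L.~Zdeborová, \emph{Information-theoretic thresholds from the cavity method}, Adv.\ Math.\ \textbf{333} (2018).

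\bibitem[DS]{DS} P.~Diaconis and M.~Shahshahani, \emph{Generating a random permutation with random transpositions}, Z.\ Wahrsch.\ Verw.\ Gebiete \textbf{57} (1981).

\bibitem[HLS]{HLS} H.~Hatami, L.~Lovász and B.~Szegedy, \emph{Limits of locally-globally convergent graph sequences}, Geom.\ Funct.\ Anal.\ \textbf{24} (2014), arXiv:1205.4356.

\bibitem[Hru]{Hru} E.~Hrushovski, \emph{On pseudo-finite dimensions}, Notre Dame J.\ Form.\ Log.\ \textbf{54} (2013).

\bibitem[Mar]{Mar} K.~Marton, \emph{A simple proof of the blowing-up lemma}, IEEE Trans.\ Inform.\ Theory \textbf{32} (1986).

\bibitem[Mau]{Mau} B.~Maurey, \emph{Construction de suites symétriques}, C.\ R.\ Acad.\ Sci.\ Paris \textbf{288} (1979).

\bibitem[Mon]{Mon} A.~Montanari, \emph{Estimating random variables from random sparse observations}, Eur.\ Trans.\ Telecommun.\ \textbf{19} (2008).

\bibitem[OV]{OV} F.~Otto and C.~Villani, \emph{Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality}, J.\ Funct.\ Anal.\ \textbf{173} (2000).

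\bibitem[RN]{RN} C.~Ryll-Nardzewski, \emph{On stationary sequences of random variables and the de Finetti's equivalence}, Colloq.\ Math.\ \textbf{4} (1957).

\bibitem[SS]{SS} S.~Shelah and J.~Spencer, \emph{Zero-one laws for sparse random graphs}, J.\ Amer.\ Math.\ Soc.\ \textbf{1} (1988).

\bibitem[Shr]{Shr} C.~Shriver, \emph{Typical sofic entropy and local limits for free group shift systems}, arXiv:2308.08041.

\bibitem[Tho]{Tho} R.~Thornton, \emph{Limits of sparse hypergraphs}, arXiv:2410.17483.

\bibitem[Wor]{Wor} N.~C. Wormald, \emph{Models of random regular graphs}, Surveys in Combinatorics 1999, Cambridge University Press.

\end{thebibliography}

\end{document}
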